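\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathcal X}
\newcommand{\ee}{\mathfrak e}
\newcommand{\si}{\operatorname{si}}
\title{Stable Intersection Numbers in Quilted Floer Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that Floer's lower bound for the number of transverse intersection points of a monotone pair of Lagrangians, or of a cyclic set of Lagrangian correspondences, is sharp after stabilization. More precisely, every based complex that is simple homotopy equivalent to the Floer complex is realized by a Hamiltonian isotopy of a stabilization.
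\end{abstract}

\section{Introduction}

\subsection{Lagrangian correspondences and stabilization}

A cyclic set of Lagrangian correspondences folds into a pair of Lagrangians in a product of symplectic manifolds. The intersection points of this pair generate the quilted Floer complex of Wehrheim and Woodward \cite{WW}. Under monotonicity assumptions, its cohomology does not change when two adjacent correspondences are replaced by their embedded composition. This is the theorem of Wehrheim--Woodward \cite{WWc} and Lekili--Lipyanskiy \cite{LL}. Floer cohomology thus bounds the number of intersection points from below, in a way that survives Hamiltonian isotopy and geometric composition. We ask whether it is the best such bound.

We work throughout with the folded pair $L_0,L_1\subset(M,\omega)$. The Lagrangians are closed, connected and transverse. The manifold $M$ is connected, and is closed, or Liouville of finite type, or a product of the two. A \emph{stable deformation} of $(L_0,L_1)$ is a transverse pair
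\[
\big(\phi(L_0\times\R^k),\ L_1\times i\R^k\big)\quad\text{in } M\times\C^k,
\]
where $k\ge0$ and $\phi$ is a compactly supported Hamiltonian diffeomorphism. The \emph{stable intersection number} $\si(L_0,L_1)$ is the least number of intersection points of a stable deformation.

Stabilization is an instance of geometric composition. Replace $\C^k$ by a large square torus $T$, and let $T_0,T_1$ be the images of $\R^k,i\R^k$. In the sequence $pt\to M\to M\times T\to pt$ formed by $L_0$, $\Delta_M\times T_0$ and $L_1\times T_1$, both compositions are embedded. One returns $(L_0,L_1)$ and the other gives $(L_0\times T_0,L_1\times T_1)$. So a lower bound that is invariant under Hamiltonian isotopy and embedded composition cannot exceed $\si(L_0,L_1)$.

\subsection{The Floer complex and the stable intersection number}

Let $\PP$ be the space of paths from $L_0$ to $L_1$. A loop in $\PP$ has an area and a Maslov index $\mu$. We assume that $L_0,L_1$ are oriented and spin, and that for some $\tau>0$:
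\begin{equation}\label{mon}
\begin{array}{c}
\text{every loop in $\PP$ has area $\tau\mu$;}\\
\text{the minimal Maslov index of disks on $L_0$ and on $L_1$ is at least $3$.}
\end{array}
\end{equation}
These are the conditions of \cite[Theorem 2]{LL}. They include exact pairs for which $\mu$ vanishes. For a component $\PP_c$, let $N_c\ge0$ generate the image of $\mu$, and let $\pi_c\subset\pi_1(\PP_c)$ be its kernel. The integral Floer cohomology $HF_c^*$ of this component is graded by $\Z/N_c$.

We begin with the simplest case of the main result.

\begin{theorem}\label{simple}
Assume \eqref{mon}, and suppose that every $\pi_c$ is trivial. Let $b_{c,i}$ be the rank of $HF^i_c$, and $t_{c,i}$ the least number of generators of its torsion subgroup. Then
\[
\si(L_0,L_1)=\sum_c\ \sum_{i\in\Z/N_c}(b_{c,i}+2t_{c,i}).
\]
\end{theorem}

This applies, for example, to any two Lagrangian spheres in a Milnor fibre of complex dimension at least $3$. It also applies to simply connected spin Lagrangians in a simply connected monotone manifold with $\pi_2=\Z$ and minimal Chern number at least $2$.

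For the general statement, grade the ring $\Lambda_c=\Z[\pi_1(\PP_c)]$ by $\mu$. The lifts of the intersection points to the universal cover of $\PP_c$ generate a Floer complex $(C_c,\delta)$, which is a free graded $\Lambda_c$-module. A choice of one lift of each point is a basis. Two based complexes are \emph{simple homotopy equivalent} if they are related by finitely many of the following moves and their inverses:
\begin{itemize}
\item[(a)] multiply a basis element by $\pm g$, with $g\in\pi_1(\PP_c)$;
\item[(b)] replace a basis element $x$ by $x\pm gx'$, where $x'\ne x$ is a basis element and $\deg gx'=\deg x$;
\item[(c)] add a direct summand with basis $x,y$ and $\delta x=y$.
\end{itemize}

\begin{theorem}\label{main}
Assume \eqref{mon}. Let $D_c$ be finitely generated based complexes, all but finitely many of them zero. They are the Floer complexes of a stable deformation of $(L_0,L_1)$ if and only if each $D_c$ is simple homotopy equivalent to $C_c$. In particular,
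\[
\si(L_0,L_1)=\sum_c\min\{\operatorname{rank}D:\ D\text{ is simple homotopy equivalent to }C_c\}.
\]
\end{theorem}

Thus products, higher-dimensional moduli spaces and Floer homotopy types give no better stable bound for transverse intersections than the Floer complex does. For degenerate intersections such structures do give additional information; see \cite{Bl}.

The first step of the proof needs neither monotonicity nor spin structures. It says that holomorphic strips are the only obstruction to changing the actions of the intersection points.

\begin{theorem}\label{rearr}
Let $a:L_0\cap L_1\to\R$ be a function. Suppose that, for some $J$, every nonconstant $J$-holomorphic strip of finite energy from $x$ to $y$ has area greater than $a(x)-a(y)$. Then there is a stable deformation whose intersection points correspond bijectively to the original ones, and in which the area of every homotopy class of strips from $x$ to $y$ is increased by $a(y)-a(x)$.
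\end{theorem}

Theorem \ref{simple} is the analogue for the action functional of Smale's theorem on minimal Morse functions \cite{Sm}. The closest earlier results concern two Hamiltonian isotopic Lagrangians, where the answer can be expressed through the topology of one of them. Eliashberg and Gromov \cite{EG} related intersections in cotangent bundles to stable Morse numbers, and Damian \cite{Da} identified those numbers with minimal ranks of complexes. See \cite{DG,Fr} for further lower bounds of this kind, and \cite{OA} for an example of a Hamiltonian diffeomorphism attaining the integral Floer bound. The invariance of the simple homotopy type, which is the ``only if'' part of Theorem \ref{main}, goes back to M.~Sullivan \cite{MS} and Abouzaid--Kragh \cite{AK}. What is new here is the converse, for pairs that need not be isotopic or have generating functions.

The main idea is as follows. After stabilization, a large class of nonlocal perturbations of the action functional becomes Hamiltonian. Among these we find Lyapunov functions for Floer's equation, by a method familiar for finite-dimensional flows (compare \cite{DS,FP}). Floer's equation does not define a flow, but it is linear in the derivative of the path, and this is enough. We use such a function to bring two consecutive degrees to one level of the action. There a reduction in the spirit of \cite{CZ} produces a finite-dimensional cobordism, on which handle theory applies.

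We do not estimate the number $k$ of stabilizations, and we make no claim for $k=0$ or for negatively monotone pairs. For a cyclic set of correspondences, our isotopies need not respect the factors of the product.

\section{Perturbations of the action functional}

\subsection{The chain complex and continuation}\label{cont}

Paths are of class $H^1$, and $\|\cdot\|$ is the $L^2$ norm. The action is the multivalued function with $d\A_\gamma(\eta)=\int_0^1\omega(\eta,\gamma')\,dt$. Almost complex structures $J=(J_t)$ are compatible, and of the usual convex product form at infinity. The differential counts solutions of $\partial_su=-J\partial_tu$, along which $\A$ increases. On the cover $\widetilde\PP_c$ with fundamental group $\pi_c$, both action and degree are single valued.

Every stable deformation fits in $M\times T$ for a large torus $T$, and the resulting pair satisfies our assumptions and has a homotopy equivalent path space. Conversely, a Hamiltonian isotopy of $M\times T$ lifts to one of $M\times\C^k$ with bounded Hamiltonian and bounded speed. The lifted Lagrangians have the same intersection points and strips as their images. Cutting the Hamiltonian off far away changes neither the intersection points nor, by the monotonicity lemma, the strips of bounded energy. So stable deformations can be iterated while keeping the Lagrangians closed. In particular we may assume that $\dim M=2n\ge6$.

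We recall the local form of continuation \cite{Fl,Po}. Suppose that the intersection of a possibly nontransverse pair is a finite disjoint union of compact sets, each lifting to some $\widetilde\PP_c$ with constant action. Call the lifts \emph{clusters}. For small transverse perturbations, solutions of small energy stay close to one cluster, and they define its \emph{local complex}. The continuation map between two small perturbations does not decrease the action of clusters. Between distinct clusters of equal action it vanishes, and on a single cluster it is the local continuation map. For a transverse point this last map is the identity.

Call a transverse pair \emph{self-indexed} if on each $\widetilde\PP_c$ the action of an intersection point depends only on its degree.

\begin{lemma}\label{inv}
The simple homotopy type of $C_c$ is invariant under stable deformation. For a self-indexed pair the based complex is independent of $J$, and it is constant in a family of self-indexed pairs.
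\end{lemma}

\begin{proof}
Order the intersection points by $\A-\tau\deg$, which does not depend on the lift. For a change of $J$, or a small change of a transverse pair, the continuation map is unitriangular in this order, as in the energy argument of \cite{LL}. So it is a product of moves (b). For self-indexed pairs it is the identity.

A generic isotopy fails to be transverse at finitely many births and deaths. Just after a birth, the new points $x,y$ are joined by a single strip of small area, so the coefficient of $y$ in $\delta x$ is $\pm g$. Moves (a) and (b) split off the summand spanned by $x$ and $\delta x$. The continuation map, followed by the projection to the quotient by this summand, is again unitriangular.
\end{proof}

\subsection{Defining the perturbations}

A \emph{potential} on $\PP\times\R^d$ is the last term $G=\xi_r$ of a finite list of functions
\[
\xi_i(\gamma,p)=\int_0^1g_i\big(t,\gamma(t),p,\xi_1,\dots,\xi_{i-1}\big)\,dt .
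\]
Here the $g_i$ are smooth, bounded with all derivatives, and independent of the point of $M$ outside a compact set. A smooth function of finitely many potentials is a potential. Potentials are bounded and $C^0$-continuous, and they have bounded $L^2$ gradients. They separate points.

A \emph{functional} is a sum $F=\A+Q(p)+G$, with $Q$ a nondegenerate quadratic form and $G$ a potential. The word ``near'' refers to the $C^0$ topology unless we say otherwise. The sets $\{\|\gamma'\|+|p|\le R\}$ are compact in this topology, and we call their subsets \emph{bounded}.

\begin{lemma}\label{real}
For every functional $F$ there is a pair $(\phi(L_0\times\R^k),L_1\times i\R^k)$ whose intersection points correspond to the critical points of $F$, with the same actions. Transverse points correspond to nondegenerate critical points. The construction works in compact families.
\end{lemma}

\begin{proof}
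Treat the $\xi_i$ with $i<r$ as variables, introduce multipliers $\eta_i$, and put
\[
H=Q(p)+g_r+\sum_{i<r}\big(\kappa(\eta_i)\,g_i-\eta_i\xi_i\big).
\]
Here $\kappa$ has compact support, satisfies $|\kappa(\eta)|\le|\eta|$, and is the identity on a large interval. At a critical point of $\A+\int H\,dt$, the equations $\partial/\partial\xi_i=0$ bound $\eta_{r-1},\eta_{r-2},\dots$ in turn, independently of $\kappa$. So $\kappa$ is the identity there. By the method of Lagrange multipliers the critical points and values are those of $F$, and the Hessians differ by a nondegenerate form.

Write $H=Q'+H'$, where $Q'=Q-\sum\eta_i\xi_i$ is a form on the space $\R^k$ of parameters. Since $H'$ and its first derivatives are bounded, we can cut it off at large values of the parameters without creating critical points. Regard $H$ as a Hamiltonian on $M\times T^*\R^k$ that is independent of the momenta. The critical points are its chords from $L_0\times\R^k$ to $L_1\times\R^k$. The flow of $Q'$ takes $\R^k$ to a transverse Lagrangian subspace. The flow of $H'$ then moves only a compact part of the first Lagrangian, so it can be given compact support.
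\end{proof}

Finitely many potentials can be presented by one list with different last terms $g_r$. A variable on which neither $g_r$ nor any other $g_i$ depends can be decoupled by scaling its integrand to zero, and it then contributes a plain stabilization. These deformations keep the critical points, their actions and their nondegeneracy. By Lemma \ref{inv}, a self-indexed functional therefore has a well-defined based complex, and this complex is constant in families.

\section{Lyapunov functions for Floer's equation}

\subsection{Compactness and regularity}

Let $\XX=\PP\times\R^d$, with points $w=(\gamma,z)$, and let $F_0$ be a functional with finitely many critical points. Embed $M$ in a Euclidean space, with a tubular neighbourhood of uniform width and an induced metric equivalent to the given one.

We consider vector fields $X$ on $\XX$, with values in $L^2$, for which $X$ and the \emph{energy density} $\ee=dF_0(X)$ have the form
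\[
X(w)=T(w)\gamma'+r(w),\qquad \ee(w)=\langle B(w)\gamma',\gamma'\rangle+\langle l(w),\gamma'\rangle+k(w).
\]
We call $X$ \emph{admissible} if the following conditions hold.
\begin{itemize}
\item The operators $T,B$ on $L^2$ and the vector $l$ are uniformly bounded, $B$ is uniformly positive, $k$ is bounded below, and $\|r\|\le C(1+|z|)$.
\item All coefficients are $C^0$-continuous in $w$. For operators this refers to strong convergence of the operators and their adjoints.
\item $\ee\ge c(\|\gamma'\|^2+|z|^2)-C$. The field vanishes at the critical points of $F_0$, and $\ee>0$ elsewhere.
\end{itemize}
Floer's field $-J\gamma'$ is admissible for $F_0=\A$.

We write $X_j\to X$ if the constants are uniform, and the coefficients of $X_j$ at $w_j$ converge to those of $X$ at $w$ whenever $w_j$ is bounded and tends to $w$. In that situation $\gamma_j'\to\gamma'$ weakly, and expanding the quadratic term around $\gamma'$ gives
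\begin{equation}\label{lsc}
\ee_j(w_j)\ge\ee(w)+c\|\gamma_j'-\gamma'\|^2+o(1).
\end{equation}

A \emph{trajectory} is a map $w=(u,z):\R\to\XX$, defined almost everywhere, with $u\in W^{1,2}_{loc}$ and $\partial_sw=X(w)$. Its \emph{energy} is $\int\ee(w)\,ds$. Fix \emph{observables} $E_i=\int g_i(t,\gamma,z)\,dt$, $i\ge1$, where the $g_i$ are $C^1$-dense among the smooth functions supported in any given compact set. Limits as $s\to\pm\infty$ are understood in the topology defined by the observables. On bounded sets it agrees with the $C^0$ topology.

\begin{lemma}\label{compact}
Let $X_j\to X$. Let $w_j:\R\to\XX$ be measurable maps of bounded energy, which tend to critical points $x$ and $y$ as $s\to-\infty$ and $s\to+\infty$. Suppose that for each $i$,
\[
E_i(w_j(s'))-E_i(w_j(s))-\int_s^{s'}dE_i(X_j)(w_j)\longrightarrow0
\]
uniformly in $s,s'$. Then, after passing to a subsequence, there is a finite chain of possibly constant $X$-trajectories from $x$ to $y$ with the following properties. For one of its members $w=(u,z)$, we have $E_i(w_j)\to E_i(w)$ locally uniformly for all $i$. Moreover,
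\[
\text{energy of the chain}+c\limsup\int_{-1}^1\|\partial_tu_j-\partial_tu\|^2ds\ \le\ \liminf\,(\text{energy of }w_j).
\]
\end{lemma}

\begin{proof}
On a finite interval, $\partial_tu_j$ and $z_j$ are bounded in $L^2$. The functions $E_i(w_j)$ are therefore asymptotically equicontinuous, and a subsequence converges locally uniformly for every $i$. Outside a set of times of measure $O(R^{-2})$, the point $w_j(s)$ lies in the compact set $\{\|\gamma'\|+|z|\le R\}$, whose points the observables separate. Hence $w_j$ converges in measure, for the $C^0$ metric, to a map $w$, and $\partial_tu_j\to\partial_tu$ weakly in $L^2$.

The coefficients of $X_j$ converge in measure, and $X_j$ is affine in $\gamma'$. So we may pass to the limit and obtain $\frac d{ds}E_i(w)=dE_i(X)(w)$ for all $i$. By density, $w$ is a trajectory. The expansion that gave \eqref{lsc}, with dominated convergence and Fatou's lemma, gives the integrated form of \eqref{lsc} on any finite interval.

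Fix small disjoint neighbourhoods of the critical points in the topology of the observables. By \eqref{lsc}, outside slightly smaller neighbourhoods the densities $\ee_j$ have a positive lower bound for large $j$. With equicontinuity this has two consequences. Trajectories of finite energy converge to critical points at both ends, and the times at which $w_j$ is outside the fixed neighbourhoods are covered by a bounded number of unit intervals. Add $[-1,1]$ to these intervals, group those that stay at bounded distance as $j\to\infty$, and take a limit centred at each group. Between consecutive groups $w_j$ stays in one neighbourhood, so the limits form a chain.
\end{proof}

\begin{lemma}\label{reg}
Let $u$ be a $W^{1,2}_{loc}$ map of the strip with boundary values in $L_0$ and $L_1$. If $|\partial_su+J\partial_tu|\le\frac14|\partial_tu|+C$, then $u$ is continuous. On an open set where $\partial_su+J\partial_tu=0$, it is smooth.
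\end{lemma}

\begin{proof}
This is Morrey's argument; compare \cite{Ye}. The hypothesis gives $|du|^2\le C(\omega(\partial_su,\partial_tu)+1)$. Let $E(r)$ be the Dirichlet integral over a small disk or boundary half-disk of radius $r$. For almost every $r$, the image of its circular boundary has length $\lambda$ with $\lambda^2\le CrE'(r)$.

If $\lambda$ is not small, then $E(r)\le C\lambda^2$ trivially. If it is small, the curve has a local filling of energy at most $C\lambda^2$. Together with $u$, this filling forms a $W^{1,2}$ sphere, or a disk with boundary on $L_0$ or $L_1$, of small energy. Such a map has zero symplectic area. Indeed, its mean oscillation is small at every scale, so mollification and projection deform it to a nearly constant map \cite{SU,BN}.

In both cases $E(r)\le C(rE'(r)+r^2)$. So $E(r)$ decays like a power of $r$, and $u$ is H\"older continuous. Continuous $W^{1,2}$ solutions of the Cauchy--Riemann equation are smooth up to the boundary \cite{IS}.
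\end{proof}

\subsection{Construction of the Lyapunov function}

\begin{proposition}\label{lyap}
Let $X$ be admissible. Let $S\subset\XX$ be a compact set that consists of all the critical points and some trajectories of finite energy. Let $G_0$ be a potential, and put $\ell=d(F_0+G_0)(X)$. Suppose that:
\begin{itemize}
\item[(i)] $\ell=0$ on $S$, and $\ell>0$ on $U\setminus S$ for a neighbourhood $U$ of $S$;
\item[(ii)] every trajectory of finite energy that is not contained in $S$, running from $x$ to $y$, satisfies $\int\ee\,ds+G_0(y)-G_0(x)>0$.
\end{itemize}
Then there is a potential $G$, equal to $G_0$ near $S$, such that $d(F_0+G)(X)>0$ outside $S$.
\end{proposition}

\begin{proof}
The set $\mathcal B=\{w\notin S:\ell(w)\le0\}$ is bounded and disjoint from $U$. So its closure is compact and disjoint from $S$. For $j\ge2$, put
\[
\kappa_j=\min(\ee/j,\ell)\ \text{ outside }\mathcal B,\qquad\kappa_j=\ee/j\ \text{ on }\mathcal B,\qquad c_j=\ee-\kappa_j .
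\]
Then $\kappa_j>0$ outside $S$, $c_j\ge(1-1/j)\ee\ge0$, and $\ell-\kappa_j\ge0$ outside $\mathcal B$.

Let $E=(G_0,E_1,\dots,E_j):\XX\to\R^{j+1}$. Write $\xi^0$ for the first coordinate on $\R^{j+1}$, and $U_j$ for the open $1/j$-neighbourhood of $E(S)$. A \emph{pseudo-orbit} is a step function $w:[0,T]\to\XX$, $T\ge0$, together with a polygonal path $\xi$ in $\R^{j+1}$, such that
\[
\dot\xi=dE(X)(w),\qquad\sup|\xi-E(w)|<1/j .
\]
We claim that, for some $j$, every pseudo-orbit with both ends in $U_j$ satisfies
\begin{equation}\label{cost}
\int_0^Tc_j(w)\,ds+\xi^0(T)-\xi^0(0)\ge0 .
\end{equation}

Suppose not, and choose a counterexample for each $j$. The left side of \eqref{cost} equals $\int(\ell-\kappa_j)(w)\,ds$, so the counterexample visits $\mathcal B$. Translate that visit to time $0$. Its energy is bounded independently of $j$, because $G_0$ is bounded. Extend it at both ends by half-trajectories in $S$, through points whose images under $E$ are within $1/j$ of the ends of $\xi$. Since $\ell=0$ on $S$, we obtain maps $w_j$ as in Lemma \ref{compact}, running from $x$ to $y$, with
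\[
\int\ee(w_j)\,ds+G_0(y)-G_0(x)\le o(1).
\]
Each member of the limiting chain contributes a nonnegative amount to this expression. The member centred at time $0$ passes through the closure of $\mathcal B$, so its contribution is positive by (ii). This contradiction proves the claim.

Fix such a $j$ and a constant $K>\sup|G_0|+1$. Define
\[
\Psi(\zeta)=\min\Big(K,\ \inf\Big\{-\xi^0(0)+\int_0^Tc_j(w)\,ds\Big\}\Big),
\]
where the infimum is over pseudo-orbits from $U_j$ to $\zeta$. This function is bounded. It is upper semicontinuous, because pseudo-orbits can be translated slightly. By \eqref{cost} it equals $-\zeta^0$ on $U_j$.

Fix $w\in\XX$. Appending a step to a pseudo-orbit shows that
\[
\Psi\big(\zeta+s\,dE(X)(w)\big)\le\Psi(\zeta)+s\,c_j(w)
\]
for all $\zeta$ within $1/(2j)$ of $E(w)$ and all small $s>0$. Let $\widetilde\Psi$ be the convolution of $\Psi$ with an even mollifier of radius less than $1/(2j)$. The inequality survives averaging over $\zeta$. Hence the potential $G=-\widetilde\Psi\circ E$ satisfies $dG(X)\ge-c_j$, that is, $d(F_0+G)(X)\ge\kappa_j$. Finally, $G=G_0$ near $S$.
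\end{proof}

\subsection{Proof of Theorem \ref{rearr}}

Take $d=0$, $F_0=\A$, $X=-J\gamma'$ and $S=L_0\cap L_1$. Let $G_0$ be a potential equal to $a(x)$ near each $x\in S$. By Lemma \ref{reg}, the trajectories of finite energy are the usual holomorphic strips, so Proposition \ref{lyap} applies. The functional $\A+G$ has critical set $S$, and it equals $\A+a(x)$ near $x$. Now apply Lemma \ref{real}.\qed

\medskip
Under \eqref{mon}, take $J$ generic and $a=\tau\deg-\A$. A nonconstant strip has index at least $1$, so the hypothesis of Theorem \ref{rearr} holds. Thus \emph{every pair satisfying \eqref{mon} has a self-indexed stable deformation}.

\section{Realizing the elementary moves}

In this section the pair is self-indexed and satisfies \eqref{mon}. Fix a component, which we drop from the notation, and an integer $k$. We will replace the points of degrees $k$ and $k+1$ modulo $N$ by the critical points of a Morse function on a cobordism.

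Choose Darboux charts $\psi_x$ at the intersection points that take $(\R^n,i\R^n)$ to $(L_0,L_1)$. Choose $J$ standard in smaller such charts, and generic elsewhere, so that all strips are regular \cite{FHS}. Let $\Gamma\subset\widetilde\PP$ consist of the points of degrees $k$ and $k+1$, called \emph{vertices}, and the strips from the former to the latter. By compactness and unique continuation, $\Gamma$ is a finite graph that projects injectively to $\PP$.

Choose a nondecreasing function $b:\Z\to\R$ with $b(k)=0$ and $b(i+N)=b(i)+\tau N$, such that $b(i+1)=b(i)$ exactly when $i\equiv k \pmod N$. Put $a=b(\deg)-\A$, and on the other components put $a=\tau\deg-\A$. The \emph{adjusted energy} of a trajectory from $x$ to $y$ is its energy plus $a(y)-a(x)$. By regularity of $J$, every nonconstant strip has nonnegative adjusted energy, and equality holds exactly for the edges of $\Gamma$.

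\subsection{Charts and the truncated vector field}

A \emph{framing} of a path $\gamma$ is a unitary trivialization of $\gamma^*TM$ that takes $\R^n$ to $TL_0$ at $t=0$ and $i\R^n$ to $TL_1$ at $t=1$, together with lifts of these two frames to the spin structures. The space of framings fibres over $Spin(n)^2$ with fibre $\Omega U(n)$. So its components are indexed by $\Z$ and are simply connected. Over $\widetilde\PP$ we can fix one component continuously. Then framings exist over any $2$-complex mapping to $\widetilde\PP$, and they extend from subcomplexes. At a vertex $x$ we may use the framing given by $\psi_x\circ\operatorname{diag}(e^{i\pi jt},1,\dots,1)$ for a suitable integer $j$, after reflecting $\psi_x$ if necessary.

Choose a smooth family of Darboux charts of uniform radius, indexed by $t$ and a unitary frame. We take them adapted to $L_0$ and $L_1$ at $t=0$ and $t=1$, and linear in the coordinates $\psi_x$ at the intersection points. Fix a small absolute constant $\theta>0$. Then fix $\rho>0$ such that $|J-i|\le\theta$ on the ball $B(4\rho)$ in all these charts.

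Add edges to $\Gamma$ to obtain a nonempty connected graph mapping to $\widetilde\PP$. Embed this graph in $\R^6$, and choose regular neighbourhoods $Z_1\subset\operatorname{int}Z_0$. Smoothing gives a family of framed paths parametrized by $z\in Z_0$, and hence charts $\psi_{z,t}:B(4\rho)\to M$. We arrange that the family is constant, of the above form, near each vertex, and that it is arbitrarily close to the given family over $\Gamma$. A point $(\gamma,z)$ of $\XX=\PP\times\R^6$ with $\gamma(t)=\psi_{z,t}(v(t))$ then has coordinates $(z,v)$, and it has a preferred lift to $\widetilde\PP\times\R^6$.

Let $D=-i\,d/dt$, with boundary conditions $(\R^n,i\R^n)$, and let $\A_0(v)=\frac12\langle Dv,v\rangle$. In these coordinates,
\begin{equation}\label{chart}
\A=\A_0(v)+\int_0^1H_0(t,z,v(t))\,dt
\end{equation}
for a smooth function $H_0$. The operator $D$ is self-adjoint and invertible. Let $\Pi$ be its spectral projection for $[-m,m]$, with image $V_m$. Write $\xi=\Pi v$ and $v^\perp=v-\xi$. We regard $Z_0\times\{\xi\in V_m:\|\xi\|_\infty<4\rho\}$ as a submanifold of $\XX$. After cutting off the coordinates outside $B(3\rho)$ and near $\partial Z_0$, the components of $\xi$ and the integral in \eqref{chart} are potentials.

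By the Stone--Weierstrass theorem there is a potential $h_0:\PP\to\R^6$ that approximates the embedding of $\Gamma$. We take it constant near each intersection point. At the vertices it agrees with the embedding, and at the other intersection points it takes distinct values outside $Z_0$. Multiply it by a slowly varying cutoff in $z$ to get a potential $h(\gamma,z)$ with $|\partial_zh|\le\frac12$. Put
\[
F_0=\A-\tfrac12|z-h|^2,\qquad X=\big(-J\gamma',\ -\alpha(z-h)\big).
\]
For large $\alpha$ we have $\ee\ge\frac12\|\gamma'\|^2+|z-h|^2$, so $X$ is admissible. The critical points of $F_0$ are the points $(x,h_0(x))$. Scaling $h$ to zero shows that $F_0$ has the original based complex.

A trajectory of finite energy is a strip $u$ together with the unique bounded solution $z$, which lies within $O(1/\alpha)$ of $h_0(u)$. We may therefore assume that the trajectories over $\Gamma$ satisfy $z\in\operatorname{int}Z_1$ and $\|v\|_\infty\le\rho/2$.

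In coordinates, $X$ has the form
\[
\dot z=n_1(z,v),\qquad\dot v=Dv+\Theta(t,z,v(t))\,v'+n_2(z,v).
\]
Here $|\Theta|\le\theta$, and $n_1,n_2$ are uniformly bounded and involve no derivatives of $v$. Extend the coefficients to all $v$ by composing with a smooth map $\C^n\to B(4\rho)$ that is the identity on $B(3\rho)$. Define the truncation $X_m$ by
\[
\dot z=n_1(z,\xi),\qquad\dot v=Dv+\Pi\big(\Theta(t,z,\xi)\,\xi'+n_2(z,\xi)\big).
\]
It is the product of a vector field $Y$ in the variables $(z,\xi)$ and the linear field $\dot v^\perp=Dv^\perp$.

Let $\mathcal N=\{z\in Z_1,\ \|v\|_\infty\le\rho\}$. Choose a continuous cutoff $\chi_0$ that equals $1$ near $\mathcal N$ and is supported in $\{z\in\operatorname{int}Z_0,\ \|v\|_\infty<2\rho\}$. Put
\[
X^m=\chi_0X_m+(1-\chi_0)X,\qquad\ee^m=dF_0(X^m).
\]

These fields are admissible for large $m$, and $X^m\to X$. Indeed, $\|\xi'\|\le\|v'\|$ and $\theta$ is small, so the bounds are uniform. The convergence holds because $\Pi\to1$ strongly and $\|v^\perp\|_\infty\le Cm^{-1/2}\|v'\|$. It remains to check positivity. Near a vertex, $X$ is linear and commutes with $\Pi$. So $X^m=X$ on an $H^1$-neighbourhood of the critical points that is independent of $m$. By \eqref{lsc}, a sequence of points with $\ee^m\le0$ has a subsequence converging in $H^1$ to a critical point, so its terms are eventually critical.

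Finally, $|X^m-X|\le C\theta|\gamma'|+C_m$ pointwise in $t$, with $C$ absolute. By Lemma \ref{reg}, trajectories of $X^m$ are continuous.

\subsection{Collapsing two degrees to one level}

\begin{lemma}\label{trap}
For large $m$, every nonconstant $X^m$-trajectory of adjusted energy at most $0$ lies in the interior of $\mathcal N$.
\end{lemma}

\begin{proof}
Otherwise there are such trajectories $w_m=(u_m,z_m)$, with $m\to\infty$, for which $w_m(0)$ is not in the interior of $\mathcal N$. Apply Lemma \ref{compact}. Each member of the chain has nonnegative adjusted energy, and the total is at most $0$. So the nonconstant members lie over edges of $\Gamma$, and $\partial_tu_m\to\partial_tu$ strongly on $[-1,1]\times[0,1]$. There is a nonconstant member, for otherwise $w_m$ would have equal ends and energy at most $0$. Thus the limit $w=(u,z)$ lies over $\Gamma$. Also $z_m\to z$ uniformly on $[-1,1]$.

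We first show that $u_m$ stays in $\psi_{z_m,t}(B(3\rho))$ for $|s|\le\frac12$ and large $m$. Suppose that it leaves this ball at points $p_m\to p$. Choose a small disk or half-disk about $p$ such that a subsequence of $u_m$ converges uniformly to $u$ on its circular boundary. Wherever $u_m$ is outside the closed ball of radius $2\rho$, the cutoff $\chi_0$ vanishes and $u_m$ is holomorphic. Hence the part of the disk that maps to a ball of radius $c\rho$ about $u_m(p_m)$ is a proper holomorphic curve in that ball, possibly with boundary on $L_0$ or $L_1$. By the monotonicity lemma \cite{Si} its area is at least $c'\rho^2$. For a small enough disk, this contradicts the strong convergence of $\partial_tu_m$.

So for $|s|\le\frac12$ the coordinate $v_m$ is defined, and
\[
(\partial_s-D)v_m=n_m,\qquad\|n_m\|\le\theta\|Dv_m\|+C,
\]
with $C$ independent of $m$. Let $E(r)=\int_{|s-s_0|<r}\|Dv_m\|^2ds$. On this interval write $v_m=v_1+v_2$, where $v_2$ solves the equation on the whole line with $n_m$ extended by zero. The Fourier transform in $s$ gives
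\[
\int\|Dv_2\|^2ds\le\int_{|s-s_0|<r}\|n_m\|^2ds .
\]
The part $v_1$ solves the homogeneous equation, so $\|Dv_1(s)\|^2$ is a sum of exponentials with nonnegative coefficients and is convex. For $\kappa\le\frac12$ it follows that
\[
E(\kappa r)\le C_0(\kappa+\theta^2)E(r)+Cr,
\]
where $C_0$ is absolute. Choose $\kappa$ and $\theta$ with $C_0(\kappa+\theta^2)\le\kappa^{1/2}$. Iteration gives $E(r)\le Cr^{1/2}$, and the equation gives the same bound for $\partial_sv_m$. By Morrey's lemma the $v_m$ are uniformly H\"older continuous near $s=0$. So $v_m(0)\to v(0)$ uniformly. Since $\|v(0)\|_\infty\le\rho/2$, this is a contradiction.
\end{proof}

Fix a large $m$. Let $S_0$ be the union of the vertices and the trajectories in Lemma \ref{trap}. Along these trajectories $v^\perp$ is a bounded solution of $\dot v^\perp=Dv^\perp$, so it vanishes. They are therefore orbits of $Y$ in the compact set $\mathcal N\cap\{v^\perp=0\}$.

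Conversely, $F_0$ is single valued and bounded on this compact set. So a complete orbit in it has finite energy and joins two vertices with their preferred lifts. Its adjusted energy is $0$, because $b(k)=b(k+1)$. Thus $S_0$ is an isolated invariant set of $Y$.

An isolated invariant set of a smooth flow has a smooth Lyapunov function \cite{WY,RS}. That is, there is a smooth function $g(z,\xi)$, defined near $S_0$, with $g=0$ on $S_0$ and $dg(Y)>0$ off $S_0$. By \eqref{chart} there is a potential $G_0$ such that
\[
F_0+G_0=g(z,\xi)+\A_0(v^\perp)\quad\text{near }S_0,
\]
and $G_0=a(x)$ near every other critical point $x$. Near $S_0$, the derivative of $F_0+G_0$ along $X^m$ is $dg(Y)+\|Dv^\perp\|^2$. At the vertices we also have $G_0=a$.

Let $S$ be the union of $S_0$ and the other critical points. The hypotheses of Proposition \ref{lyap} hold for $X^m$ and $S$. We obtain a functional $F_1$ such that
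\begin{equation}\label{F1}
dF_1(X^m)>0\ \text{ outside }S,\qquad F_1=F_0+G_0\ \text{ near }S.
\end{equation}
By \eqref{lsc}, outside any neighbourhood of $S$ we have $dF_1(X^m)\ge c(1+\|\gamma'\|^2+|z|^2)$ for some $c>0$.

\subsection{The cobordism}\label{cob}

A small neighbourhood of $S_0$ need not see enough of the fundamental group of $\widetilde\PP$. We use extra variables to enlarge it.

Let $Z\subset\R^6$ be obtained from $Z_0$ by attaching finitely many $1$-handles and $2$-handles, and suppose that the map to $\widetilde\PP$ is extended over $Z$. By general position, we can add in this way any finite set of generators and relations of $\pi$. The framings and charts extend over $Z$.

Put $O=\operatorname{int}Z\times\{\|\xi\|_\infty<\rho\}$, and extend the germ of $g$ to a bounded smooth function on $O$. Choose compact domains $O_2\subset\operatorname{int}O_1$ in $O$, both deformation retracts of $O$, with $S_0\subset\operatorname{int}O_2$. By \eqref{chart} there is a potential $G'$ such that $F_1+G'=g+\A_0(v^\perp)$ near $O_1$. It vanishes near the closure of a small open neighbourhood $O_0\subset O_2$ of $S_0$. We may assume that $O_0$ lies over $Z_0$, and that $g$ has no critical points in $O_0\setminus S_0$.

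Introduce variables $y=(y_+,y_-)\in\R^4\times\R^4$, and put
\[
q(y)=|y_+|^2-|y_-|^2,\qquad F'=F_1+q(y)+\beta(|y|/R)\,G' .
\]
Here $\beta=0$ on $[0,1]$ and $\beta=1$ on $[2,\infty)$. For large $R$, all critical points of $F'$ have $y=0$, so they are those of $F_1$. Near the manifold
\[
\Omega=(O_0\times\R^8)\cup(\operatorname{int}O_1\times\{|y|>2R\})
\]
we have $F'=f+\A_0(v^\perp)$, where $f=g+q$. The critical points of $f$ on $\Omega$ lie in $S_0\times0$, where $f=0$.

Choose a smooth function $s$ on $O$ such that $s>81R^4$ on $S_0$ and $s<25R^4$ outside $O_0$. We also require that $0$ be a regular value with $\{s\ge0\}=O_2$. Put
\[
\sigma=(|y|^2-9R^2)^2-s(z,\xi).
\]
Then $\{\sigma\le0\}$ is a compact subset of $\Omega$ that contains $S_0\times0$ in its interior. After adding a small constant to $s$, Sard's theorem lets us assume that $d\sigma$ and $df$ are independent where $\sigma=f=0$. They remain independent where $|\sigma|,|f|\le\sigma_0$, for some $\sigma_0>0$. For $0<3\epsilon<\sigma_0$, set
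\[
W=\{\sigma\le0,\ |f|\le\epsilon\}\ \subset\ W'=\{\sigma\le\sigma_0,\ |f|\le\sigma_0\}\ \subset\ \Omega .
\]
Then $W$ is a compact cobordism with product sides, between the manifolds $\partial_\pm W=W\cap\{f=\pm\epsilon\}$.

Both ends are connected and have fundamental group $\pi_1(Z)$. To see this, remove from $\partial_\pm W$ the subsets $\{y_+=0\}$ and $\{y_-=0\}$, which have codimension $4$. What remains is the product of $S^3\times S^3$ with the set of $(z,\xi,|y|^2)$ satisfying $\sigma\le0$ and $|y|^2>|g\mp\epsilon|$. The fibres of this set over $O_2$ are intervals containing $9R^2$, so it retracts to $O_2$.

\begin{lemma}\label{modify}
Given $C$, there are $\epsilon_1>0$ and a potential $\chi$ on $\XX$ with the following property. Let $\hat f$ be a smooth function on $\Omega$ that equals $f$ outside $W'$ and satisfies $|d\hat f|\le C$ on $W'$ and $|\hat f-f|\le\epsilon_1$. Put
\[
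F[\hat f]=F'+\chi\cdot(\hat f-f)(z,\xi,y).
\]
Then $F[\hat f]=\hat f+\A_0(v^\perp)$ near $W'$. Its critical points are those of $\hat f$ and the points of $S\setminus S_0$.
\end{lemma}

\begin{proof}
We will have $0\le\chi\le1$ and $\epsilon_1\|\nabla\chi\|\le1$. The gradient of the added term is then bounded independently of $\chi$, so all critical points lie in a bounded set that is independent of $\chi$. Choose $\chi=1$ near $O_1$, with its support in that bounded set confined to a very small neighbourhood of $O_1$. This is possible because potentials separate points.

A critical point in the support of the added term then lies in the region where $F'=f+\A_0(v^\perp)$. Differentiating in $v^\perp$ gives
\[
Dv^\perp=-(\hat f-f)\,\nabla^\perp\chi=O(\epsilon_1).
\]
For small $\epsilon_1$ the point is so close to $W'$ that $\chi=1$ near it. Hence $v^\perp=0$, and it is a critical point of $\hat f$. The remaining assertions are immediate.
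\end{proof}

We next flatten $f$ on $W$. Choose $\vartheta:\R\to\R$ that vanishes on $[-\epsilon,\epsilon]$, satisfies $0<\vartheta'\le2$ elsewhere, and is the identity outside $[-3\epsilon,3\epsilon]$. Independently of $\epsilon$, choose $\lambda:\R\to[0,1]$ that equals $1$ exactly on $(-\infty,0]$ and vanishes on $[\sigma_0,\infty)$. Put
\[
f^\flat=f+\lambda(\sigma)\big(\vartheta(f)-f\big).
\]
This function vanishes on $W$. It has no critical points outside $W$, because there the coefficient of $df$ in $df^\flat$ is positive, and $d\sigma$ is independent of $df$ wherever it occurs. Moreover, $|f^\flat-f|\le6\epsilon$, and $df^\flat$ is bounded independently of $\epsilon$. We now fix $\epsilon$ so small that Lemma \ref{modify} applies to all functions $C^1$-close to the segment from $f$ to $f^\flat$.

Let $\hat f:W\to[-\epsilon,\epsilon]$ be a Morse function that equals $f$ near $\partial W$ and whose critical values depend only on the index. Call such a function \emph{regular}, and extend it by $f$ to $\Omega$. For $0<\kappa\le1$, the function
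\[
\hat f_\kappa=(1-\kappa)f^\flat+\kappa\hat f
\]
has the same critical points as $\hat f$. For small $\kappa$, the functional $F[\hat f_\kappa]$ is a small perturbation of $F[f^\flat]$. The clusters of $F[f^\flat]$ are the lifts of $W$ and of the points of $S\setminus S_0$.

\subsection{Comparison with the Morse complex}

\begin{lemma}\label{morse}
Let $\hat f$ be regular and $\kappa$ small. The degree of a critical point of $F[\hat f_\kappa]$ in $W$ is its Morse index minus $\frac12\dim V_m$, up to a constant independent of $m$. The local complex of the cluster $W$ is the Morse complex of $\hat f$ with coefficients in $\Z[\pi]$. For two regular functions, local continuation induces the canonical isomorphism of Morse cohomologies.
\end{lemma}

\begin{proof}
The deformations described after Lemma \ref{real} apply equally to two potentials that agree near a cluster. So, near $W$, we may use a presentation in which the only auxiliary variables are $\xi\in V_m$ and its multiplier $\eta$. The resulting functional is
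\[
\A_0(v)+\langle\eta,\Pi v-\xi\rangle+\hat f_\kappa(z,\xi,y)-\A_0(\xi).
\]
For fixed parameters $(z,\xi,y,\eta)$, it has exactly one critical path in the chart, namely $v=-D^{-1}\eta$, and this path is nondegenerate. The corresponding critical value is
\[
f'=\hat f_\kappa(z,\xi,y)-\tfrac12\big\langle D^{-1}(\eta+D\xi),\eta+D\xi\big\rangle .
\]

In the charts $\psi_{z,t}$, the Hamiltonian flow for fixed parameters is a translation. Compose $\psi_{z,1}$ with the translation that moves the origin to the endpoint of the critical path. This family of charts lifts to a symplectic chart of the product of $M$ with the cotangent bundle of the parameter space $U$. It identifies our pair with the product of $(\R^n,i\R^n)$ and the pair formed by the graph of $df'$ and the zero section in $T^*U$, up to the usual sign convention. By our choice of framings, the spin structures are the trivial ones.

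Scaling $f'$ by a small positive constant does not change the local complexes, which are self-indexed, or the continuation isomorphisms. We can then apply Floer's theorem \cite{Fl,Po}: for a suitable almost complex structure, local strips and continuation solutions are gradient lines. For trivial spin structures the signs agree as well \cite[Chapter 8]{FOOO}. Finally, $f'$ is the sum of $\hat f_\kappa$ and a constant nondegenerate form of index $\frac12\dim V_m$. The remaining shift in degree is fixed by the chosen component of framings, and the degree does not depend on the presentation.
\end{proof}

Let $q_0$ be the Morse index that corresponds to degree $k$. Since $m$ is large, both $q_0$ and $\dim W-q_0$ are large.

\begin{lemma}\label{start}
There is a regular function $\hat f^0$, with critical points of indices $q_0$ and $q_0+1$ only, such that $F[\hat f^0_\kappa]$ has the original based Floer complex. The Morse differential of $\hat f^0$ is a matrix over $\Z[\pi_1(Z_0)]$ that does not depend on $Z$.
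\end{lemma}

\begin{proof}
Put $\hat f^0=f+\nu\chi_1F_0(z,\xi)$, where $\nu>0$ is small. The cutoff $\chi_1$ equals $1$ near $S_0\times0$, is independent of $y$ near $y=0$, and is supported in $\operatorname{int}W\cap(O_0\times\{|y|<R\})$. Consider the functionals
\[
(1-t)(F_0+q)+tF[\hat f^0],\qquad0\le t\le1 .
\]
For small $\nu$, all their critical points have $y=0$. We compute their derivatives along $X^m$ at $y=0$. Near $S_0$ the derivative is
\[
(1-t)\,\ee^m+t\big(dg(Y)+\|Dv^\perp\|^2+\nu\,\ee^m(z,\xi)\big).
\]
Near the other critical points it is $\ee^m$. Elsewhere it is positive for small $\nu$, by the estimate following \eqref{F1}.

So the derivative is positive except at the original critical points. Near each of these, $X^m$ has an invertible linear part, and the derivative is at least a positive multiple of the squared $H^1$ distance. It follows that these points are critical and that the Hessians there are injective, hence nondegenerate. Their actions depend only on their degrees.

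We thus have a family of self-indexed functionals. We continue it by $F[\hat f^0_\kappa]$, letting $\kappa$ decrease from $1$. By Lemma \ref{inv} the based complex is constant, and Lemma \ref{morse} gives the indices.

For small $\nu$, the gradient lines between critical points of $\hat f^0$ stay near $S_0\times0$, where $\hat f^0=g+\nu F_0+q$. This gives the last assertion.
\end{proof}

In particular, $W$ is built from either end by handles of large index. So $W$ and its two ends all have fundamental group $\pi_1(Z)$.

\subsection{Completion of the proofs of Theorems \ref{simple} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity is Lemma \ref{inv}. For sufficiency, first pass to a self-indexed stable deformation, using Theorem \ref{rearr}. Its complexes are simple homotopy equivalent to the given ones. Since stable deformations can be iterated, it suffices to realize a single move on a single component by a self-indexed stable deformation that leaves the other complexes unchanged.

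Move (a) is a change of lift or of sign. For the other moves, choose the lifts so that the move involves only the degrees $k$ and $k+1$. Let $C$ be the old complex and $C'$ the result of the move. The move comes with a chain map $\Phi':C\to C'$, which is a change of basis, an inclusion or a projection.

By Lemmas \ref{morse} and \ref{start}, the differential $\delta_k:C^k\to C^{k+1}$ is the image of a fixed matrix over $\Z[\pi_1(Z_0)]$. Choose $Z$ so that the move can be performed over $\Z[\pi_1(Z)]$. For this we attach $1$-handles representing the chosen lifts and the element $g$ in (b). If a summand is to be removed, we also attach $2$-handles that impose the finitely many relations needed for it to split off over $\Z[\pi_1(Z)]$.

The function $-\hat f^0$ presents $W$ by handles of two consecutive indices, attached to $\partial_+W$. Its handle complex is the Morse cochain complex of $\hat f^0$. Both indices and both coindices are at least $3$, and the inclusions of the ends induce isomorphisms on $\pi_1$. In this range, handle slides, the introduction of a cancelling pair, and the Whitney trick followed by cancellation realize (b), (c) and the inverse of (c), respectively \cite[Chapter 1]{Lu}. They take place away from the sides of $W$. We obtain a regular function $\hat f^1$ whose Morse complex over $\Z[\pi]$ is $\delta'_k:C'^k\to C'^{k+1}$. The canonical isomorphism of Morse cohomologies is the one induced by $\Phi'$ on the kernel and cokernel of $\delta_k$.

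For small $\kappa$, the functional $F[\hat f^1_\kappa]$ is nondegenerate and self-indexed. By Lemma \ref{real} it defines a stable deformation. Its complex $C''$ has the same basis as $C'$, and $\delta''_k=\delta'_k$ by Lemma \ref{morse}.

Both $F[\hat f^0_\kappa]$ and $F[\hat f^1_\kappa]$ are small perturbations of $F[f^\flat]$, so the description in Section \ref{cont} applies to the continuation map $\Phi:C\to C''$. It is the identity on the other components and in degrees other than $k,k+1$ modulo $N$. In degrees $k$ and $k+1$ it is the local continuation map. It therefore induces the same isomorphisms as $\Phi'$ on $\ker\delta_k$ and $\operatorname{coker}\delta_k$.

Now $\delta_{k-1}$ takes values in $\ker\delta_k$, and $\delta_{k+1}$ factors through $\operatorname{coker}\delta_k$. The same holds in $C'$ and $C''$. The identities $\delta''\Phi=\Phi\delta$ and $\delta'\Phi'=\Phi'\delta$ thus determine all the remaining differentials, also when $N=2$. They give $\delta''=\delta'$. Hence $C''=C'$ as based complexes.
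\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
When $\pi_c$ is trivial, $C_c$ amounts to a $\Z/N_c$-graded complex of free abelian groups. Split each group into its cocycles and a complement, and put each differential in Smith normal form. These changes of basis are products of moves (a) and (b). Remove the summands $\Z\xrightarrow{\,1\,}\Z$. What remains has one generator for each free summand of the cohomology, and two for each invariant factor of its torsion. So its rank is $\sum_i(b_{c,i}+2t_{c,i})$. The same normal form shows that no complex with this cohomology has smaller rank. The result follows from Theorem \ref{main}.
\end{proof}

\end{document}
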